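\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dark}{\operatorname{Dark}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Almost everything is illuminated, in every polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study illumination on flat surfaces and in polygons with mirrored
sides. Leli\`evre, Monteil and Weiss proved that on a translation
surface, and hence in a rational polygon, each point illuminates all
but finitely many points. We make their theorem effective, with an
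explicit bound depending only on the genus and the number of
singularities. We then treat arbitrary angles: in every polygon, every
point illuminates all but a set of Hausdorff dimension zero. We also
show that finitely many disjoint segment mirrors cannot trap the light
of a point source. The proofs rest on the Pestov--Uhlmann commutator
formula and use no dynamics on moduli space.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{flat surface} is a closed, connected, oriented surface $M$
assembled from finitely many Euclidean polygons by isometric
identifications of their sides. It comes with a finite set $\Sigma$ of
\emph{singularities}, consisting of the cone points and possibly some
marked points. Straight trajectories stop when they reach $\Sigma$.
When the identifications are translations, $M$ is a \emph{translation
surface}. Doubling turns any polygonal billiard into a flat surface,
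but only a rational polygon unfolds to a compact translation surface;
see \cite{MT}. Our aim is to treat the illumination problem by an
analytic method which is effective and does not need rationality.

A point $x$ \emph{illuminates} $y$ if some trajectory runs from $x$ to
$y$. We write $\Dark(x)$ for the set of points which $x$ does not
illuminate. Tokarsky \cite{Tok} showed that this set can be nonempty,
even in a polygon; see \cite{WT} for recent examples. Hubert, Schmoll
and Troubetzkoy \cite{HST} proved that it is finite on lattice
surfaces, and Leli\`evre, Monteil and Weiss \cite[Theorem 2]{LMW}
proved that it is finite on all translation surfaces. Apisa and Wright
\cite{AW} extended this to finitely blocked points on surfaces which
are not torus covers, and Wolecki \cite{Wol} showed that a rational
polygon has only finitely many dark pairs. The last three papers depend
on the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, and
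give no explicit bound on the number of dark points. Our first result
supplies one.

\begin{thm}\label{thm: bound}
There is an absolute, computable constant $C$ with the following
property. If $M$ is a translation surface of genus $g$, $x\in M$, and
$n=2g-2+\#(\Sigma\cup\{x\})$, then
$$\#\Dark(x)\le (Cn)^{9n+19}.$$
\end{thm}

Any such bound must grow at least like $n^{3/2}$; see
\S\ref{sec: examples}.

Our second and main result holds on all flat surfaces. It makes no
assumption on the angles or on the position of the source, and an
arbitrarily narrow beam of light suffices.

\begin{thm}\label{thm: main}
Let $M$ be a flat surface, let $x\in M$, and let $I$ be a nonempty open
arc of directions at $x$. The trajectories leaving $x$ with direction
in $I$ cover all of $M$ except for a set of Hausdorff dimension zero.
In particular $\Dark(x)$ has Hausdorff dimension zero.

Moreover, for almost every direction at $x$ the trajectory is dense in
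$M$.
\end{thm}

The title refers to the following consequence. Polygons are assumed to
have connected interior, and may have holes.

\begin{cor}\label{cor: polygon}
Let $P$ be any polygon and let $x\in P$. The set of points which are
not joined to $x$ by a billiard trajectory has Hausdorff dimension
zero. In particular it has zero area and is totally disconnected.
\end{cor}

For a general polygon it seems not to have been known even that this
set has empty interior. The recent theorem of OpenAI \cite{OA}, that
the billiard flow in an irrational triangle is ergodic, gives empty
interior for almost every source in such a triangle, but does not apply
to a prescribed source. We do not prove that the dark set in an
irrational polygon is finite, and this remains open.

Theorem \ref{thm: main} also answers the question of O'Rourke and
Petrovici \cite{OP} whether disjoint segment mirrors can trap all the
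light from a point. Individual rays can be trapped, even aperiodically
\cite{MSZ}.

\begin{cor}\label{cor: mirrors}
Take finitely many pairwise disjoint closed segments in the plane,
reflecting on both sides, and a point $x$ on none of them. Then almost
every ray from $x$ escapes to infinity.
\end{cor}

Both theorems come from one identity. It expresses the Dirichlet energy
of the angular average of a function on the unit tangent bundle through
the derivatives of the function along and across trajectories. For
Theorem \ref{thm: bound} we apply it to the transverse distance from a
long ray, and find that each dark point uses a definite share of the
energy. For Theorem \ref{thm: main} we apply it to a sum of thin strips
issuing from the singularities. The identity charges only for the
strips which stay clear of $\Sigma$ for a long time. A capacity
estimate with exactly the same constant then shows that nearly all
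strips do so.

\subsection{Sources of the method}
The identity is a form of the commutator formula of Pestov and Uhlmann
\cite{PU}. Angular Fourier analysis on flat surfaces with cone points
was developed by Forni and Moll \cite{FM}. The closest predecessor of
our method is \cite{OA}. It contains a version of Lemma
\ref{lem: energy}(a), and from it we take the idea of applying that
inequality to functions smoothed at scale $\delta$ and carried by long
segments staying at distance $\delta$ from $\Sigma$. The search for a
gap between scales in Lemma \ref{lem: dense} is in the spirit of
\cite{Bosh,KMS}.

\section{Preliminaries}\label{sec: prelim}

Adding $x$ to $\Sigma$ can only shorten trajectories, so we assume
throughout that $x\in\Sigma$. We rescale $M$ so that the balls of
radius $2$ about the singularities are disjoint Euclidean cones, and
write $\Sigma_r$ for the $r$-neighborhood of $\Sigma$. The notation
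$A\lesssim B$ means $A=O(B)$.

Let $SM$ be the unit tangent bundle of $M\sm\Sigma$, with local
coordinates $(z,\theta)$ and measure $dz\,d\theta/2\pi$, where $dz$ is
area. The vector fields
$$X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad
Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2$$
are globally defined and commute. They move a vector forward and to its
left, respectively. Their flows are defined almost everywhere and
preserve the measure. A function on $SM$ is \emph{even} if it is
unchanged by reversing vectors.

Fix a smooth even probability density $\kappa$ supported in
$[-\frac13,\frac13]$, and put $\chi=1_{[-1,1]}*\kappa$, so that
$\chi(0)=1$. Transverse smoothing at scale $\delta$ is the operator
$$T_\delta v=\int (v\circ e^{\delta\sigma Y})\,\kappa(\sigma)\,d\sigma .$$
It preserves evenness, and commutes with $X$ outside
$\Sigma_{\delta/2}$. The operator $\delta YT_\delta$ is given by the
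same formula with $-\kappa'$ in place of $\kappa$.

\subsection{Passages and strips}
Let $\Omega$ be the set of directions at points of $\Sigma$, with
angular measure $|\cdot|$, and let $\Theta=|\Omega|$. We identify
$\omega\in\Omega$ with the \emph{separatrix}, i.e.\ the trajectory,
that it defines.

For $\delta\le1$, a \emph{$\delta$-passage} is a vector based in
$\Sigma_\delta$ and perpendicular to the radius joining it to $\Sigma$.
The trajectory starting at such a vector runs parallel to a unique
separatrix $\omega$ from that singularity, at a signed distance $s$ to
its left, with $0<|s|<\delta$. Write $\zeta(\omega,s,t)\in SM$ for this
trajectory at time $t$, and $\zeta(\omega,0,t)$ for the separatrix
itself. In these local coordinates $X=\partial_t$, $Y=\partial_s$, and
the measure is $d\omega\,ds\,dt/2\pi$.

Let $\ell(\omega,\delta)\le\infty$ be the largest $\ell$ such that
$\zeta(\omega,s,t)$ is defined for all $|s|<\delta$ and $0<t<\ell$. We
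call this rectangle, which is immersed in $M\sm\Sigma$, the
\emph{$\delta$-strip} of $\omega$. If its length is finite, there is a
singularity on its far end, at some $|s|<\delta$.

The map $\zeta$ is injective on the set
\begin{equation}\label{eq: half}
\{(\omega,s,t): 0<|s|<\delta/2,\ 0<t<\ell(\omega,\delta)\}.
\end{equation}
Indeed, a trajectory in the middle half of a $\delta$-strip makes no
$\delta/2$-passage after its start. So $(\omega,s,t)$ is recovered by
flowing back to the most recent $\delta/2$-passage.

\subsection{The energy identity}
Write $u_0=\Pi u$ for the average of $u$ over the fibers of $SM$. Let
$H$ be the fiberwise Hilbert transform, which multiplies $e^{ij\theta}$
by $-i\operatorname{sgn}j$. Equivalently,
$$Hu(z,\theta)=\frac1{2\pi}\,\mathrm{p.v.}\!\int
u(z,\theta')\cot\frac{\theta-\theta'}2\,d\theta'.$$
It is skew-adjoint and has norm $1$ on $L^2$ of each fiber. Call a real
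function $u$ on $SM$ \emph{admissible} if $u$ and its weak derivatives
$Xu,Yu$ are bounded, and $u$ is constant over a neighborhood of
$\Sigma$. No regularity in $\theta$ is required. Put
$$\cE(u,w)=\int_M\nabla u_0\cdot\nabla w_0\,dz,\qquad \cE(u)=\cE(u,u).$$

\begin{lem}\label{lem: energy}
Let $u,w$ be admissible.
\begin{itemize}
\item[(a)] $\cE(u)\le 2\ip{Xu}{HYu}$.
\item[(b)] If $u,w$ are even, then
$\cE(u,w)=\ip{Xu}{HYw}+\ip{Xw}{HYu}$ and $HYw=YHw+Xw_0$.
\end{itemize}
\end{lem}

\begin{proof}
After subtracting constants, $u$ and $w$ have compact support. By a
partition of unity on $M$ and mollification in charts we may assume
that they are smooth. We have
$X=e^{i\theta}\partial+e^{-i\theta}\bar\partial$ and
$Y=ie^{i\theta}\partial-ie^{-i\theta}\bar\partial$. Evaluating on each
Fourier mode gives the formulas of \cite{PU}:
$$XH=HX+Y\Pi+\Pi Y,\qquad YH=HY-X\Pi-\Pi X.$$
Since $XY=YX$ and $X^2+Y^2=\Delta$, it follows that
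$XHY-YHX=\Delta\Pi+X\Pi X+Y\Pi Y$. Apply this to $u$, pair with $w$,
and integrate by parts:
$$\ip{Xu}{HYw}+\ip{Xw}{HYu}
=\cE(u,w)+\ip{\Pi Xu}{\Pi Xw}+\ip{\Pi Yu}{\Pi Yw}.$$
This gives (a). It also gives (b), because $\Pi X$ and $\Pi Y$
annihilate even functions.
\end{proof}

\section{Counting dark points on translation surfaces}\label{sec: bound}

In this section we prove Theorem \ref{thm: bound}. Here $M$ is a
translation surface, so there are exactly $n$ separatrices in each
direction and $\Theta=2\pi n$. All implied constants are absolute and
computable.

Let $Q\ge16$ and $0<w<1$. Call a direction $\theta$ \emph{$w$-bad} if
there is an open rectangle immersed in $M\sm\Sigma$, with two sides
parallel to $\theta$ and two ends of length $w$, such that:
\begin{itemize}
\item there are singularities $p$ at a corner of one end and $q$ on the
other end;
\item the component of $q-p$ perpendicular to $\theta$ has length in
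$(0,4w/Q]$.
\end{itemize}

\begin{lem}\label{lem: bad}
The set of $w$-bad directions has measure $O(n^2/Q)$.
\end{lem}

\begin{proof}
Let $e$ be the saddle connection from $p$ to $q$ across the rectangle.
By symmetry we consider only the case in which $e$ veers to the right
of the side issuing from $p$. Let $E$ be the set of oriented saddle
connections arising in this way for some $\theta$. Each $e\in E$
accounts for a set of directions of measure $O(w/(Q|e|))$. So it
suffices to prove $\sum_{e\in E}w/|e|\lesssim n^2$.

Let $I_e\subset\Omega$ consist of the directions obtained by turning
$e$ to the right through an acute angle $\alpha$ with
$w/8\le|e|\sin\alpha\le w/4$. Then $|I_e|\ge w/(8|e|)$, and it is
enough to show that no $\omega$ lies in more than $n$ of the $I_e$. In
the coordinates $(s,t)$ along $\omega\in I_e$, the point $q$ has a
position $(s_e,t_e)$ with $w/8\le s_e\le w/4$. The trapezoid
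$$\Delta_e=\{(s,t): 0<t<t_e,\ -w/4<s\le s_et/t_e\}$$
contains no singularity, since it lies in the rectangle except for a
piece within distance $1$ of $p$. The perpendicular from $q$ to
$\omega$ is an initial segment of one of the $n$ separatrices in
direction $\omega-\pi/2$.

Suppose that $\omega\in I_e\cap I_{e'}$ and that $e,e'$ give the same
separatrix. Denote their positions by $(s,t)$ and $(s',t')$, with
$t\le t'$. If $t=t'$, both endpoints are the first singularity to the
left of $\omega$ at that time, so $e=e'$. Suppose $t<t'$. Since
$(s,t)\notin\Delta_{e'}$, we have $s>s't/t'$. The points of $\omega$ at
times $t$ and $t'$ are joined by a perpendicular segment of length
$|s'-s|\le w/8$. Flow this segment back for time $t$, inside $\Delta_e$
if $s\le s'$ and inside $\Delta_{e'}$ otherwise. One of its ends
arrives at $p$, so there is a singularity at position $(s'-s,t'-t)$.
But $-w/8\le s'-s<s'(t'-t)/t'$, so this position lies in $\Delta_{e'}$,
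a contradiction.
\end{proof}

For $\theta\in[0,\pi/2]$ choose, continuously in $\theta$, a separatrix
$\omega_\theta$ from $x$ in direction $\theta$. Given $\delta$, let
$\gamma_\theta$ be its closed initial segment of length
$\ell(\omega_\theta,\delta)$.

\begin{lem}\label{lem: dense}
Let $Q=C_1n^3$, with $C_1$ a large absolute constant, and let
$L=Q^{n+2}$. For each $\delta<1/L$ there is a set
$\cG\subset[0,\pi/2]$ of measure at least $1$ such that, for
$\theta\in\cG$, the segment $\gamma_\theta$ has finite length and meets
every nonsingular closed segment of length $L\delta$ perpendicular to
$\theta$.
\end{lem}

\begin{proof}
Discard the directions which are $\frac12Q^{j+1}\delta$-bad for some
$0\le j\le n+1$. By Lemma \ref{lem: bad} they have measure at most
$1/2$ if $C_1$ is large. Discard also the countably many directions
parallel or perpendicular to a saddle connection, and let $\cG$ be what
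remains.

Fix $\theta\in\cG$ and call it vertical. All infinite vertical and
horizontal rays are dense \cite{MT}. Hence $\gamma=\gamma_\theta$ has
finite length $\ell$, and there is a singularity at horizontal distance
less than $\delta$ from its endpoint $z_*$. By symmetry assume that it
is to the right of $z_*$.

Consider the $n$ leftward separatrices and the leftward ray from $z_*$,
and record the distance each travels before it next meets $\gamma$.
These are $n+1$ numbers. So there is $r=Q^j\delta$, with $0\le j\le
n+1$, such that none of them lies in $(r,Qr]$.

Let $J_t$ be the horizontal segment consisting of the points at
distances in $(0,Qr]$ to the right of $\gamma(t)$. Suppose that some
nonsingular closed horizontal segment of length $L\delta$ misses
$\gamma$. Perturb it slightly and extend it leftward until it meets
$\gamma$. Since $Qr\le L\delta$, we find $t_0\in(0,\ell)$ such that
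$J_{t_0}$ misses $\Sigma\cup\gamma$. Let $(t_-,t_+)\subset(0,\ell)$ be
the maximal interval about $t_0$ on which this holds. The segments
$J_t$ sweep out a nonsingular rectangle of width $Qr$.

We claim that each end of this rectangle has a singularity within $2r$
of its left corner. This is clear if the end is at $t_-=0$ or at
$t_+=\ell$. Otherwise $J_{t_\pm}$ meets $\Sigma\cup\gamma$. The
leftmost such point is a singularity or $z_*$, because an intersection
with the interior of $\gamma$ would persist for nearby $t$. Its
distance from the left corner is one of the recorded numbers and is at
most $Qr$, hence at most $r$. If the point is $z_*$, there is a
singularity less than $\delta\le r$ further to the right. This proves
the claim.

Let $p$ be whichever of these two singularities is further left. The
part of the rectangle of width $Qr/2$ to the right of $p$ shows that
$\theta$ is $\frac12Qr$-bad, contrary to the choice of $\cG$.
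\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bound}]
Let $y_1,\dots,y_N$ be distinct nonsingular points of $\Dark(x)$. Take
$\delta<1/(5L)$ so small that they lie outside $\Sigma_{5L\delta}$ and
the discs $B(y_i,\delta)$ are embedded and disjoint. For $\theta\in\cG$
let $f(z,\theta)$ be the distance from $z$ to $\gamma_\theta$ along the
flow of $-Y$, and put $f=0$ for $\theta\notin\cG$. By Lemma
\ref{lem: dense}, $0\le f\le L\delta$ almost everywhere. Outside
$\Sigma_{2L\delta}$ the segment defining $f$ avoids both $\Sigma$ and
the ends of $\gamma_\theta$, so $Xf=0$ there.

Let $\phi:M\to[0,1]$ vanish on $\Sigma_{3L\delta}$, equal $1$ outside
$\Sigma_{4L\delta}$, and satisfy $|\nabla\phi|\le1/(L\delta)$. The
function $u=\phi\,T_\delta f$ is admissible, with $|Xu|\le1$ and
$|Yu|\lesssim L$. Also $Xu=0$ outside $\Sigma_{4L\delta}$, a set of
area $16\pi nL^2\delta^2$. Lemma \ref{lem: energy}(a) gives
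$$\cE(u)\lesssim nL^3\delta^2 .$$

Every point of the $\delta$-strip of $\omega_\theta$ is illuminated by
$x$, so $\gamma_\theta$ misses $B(y_i,\delta)$. Hence for
$\theta\in\cG$ the gradient of $u(\cdot,\theta)$ on $B(y_i,\delta/2)$
is $(-\sin\theta,\cos\theta)$. These vectors lie in one quadrant and
$\cG$ has measure at least $1$, so $|\nabla u_0|\gtrsim1$ on
$B(y_i,\delta/2)$. Thus $\cE(u)\gtrsim N\delta^2$, and
$N\lesssim nL^3=n(C_1n^3)^{3n+6}$. Adding the at most $n$ singular
points completes the proof.
\end{proof}

\section{Most separatrices have long strips}\label{sec: long}

From now on $M$ is any flat surface. The counting in Lemma
\ref{lem: dense} is no longer available, and this section provides a
substitute.

Let $\nu$ be a probability measure whose support lies in an embedded
open Euclidean disc in $M\sm\Sigma$. Suppose that $\nu(B(z,r))\lesssim
r^a$ for all $z,r$ and some $a\in(0,1]$. Fix $b,\eps\in(0,\frac12)$.
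Implied constants may now depend on $M,\nu,a,b,\eps$. Let $K$ be a
large parameter; $o(\cdot)$ refers to $K\to\infty$. Put
$$\eta=e^{-bK/5},\qquad V=\nu*\varphi_\eta+\eta,$$
where $\varphi_\eta$ is a standard smooth mollifier of radius $\eta$.
Then
$$\eta\le V\lesssim\eta^{-2},\qquad |\nabla\log V|\lesssim\eta^{-4}.$$
All widths used below are $O(K\eta^5)$. Over such a distance $V$
changes by a factor $1+o(1)$, a fact we use without further comment.

The measure $\nu$ has finite $a/2$-energy, that is,
$\int|\hat\nu(y)|^2|y|^{a/2-2}\,dy<\infty$ \cite[Chapters 8 and
12]{Mat}. Since $|1-\hat\varphi_\eta(y)|^2\lesssim(\eta|y|)^{a/2}$,
Plancherel's theorem gives, for Lipschitz $f$ on $M$,
\begin{equation}\label{eq: approx}
\Big|\int fV\,dz-\int f\,d\nu\Big|\lesssim\eta^{a/4}\|f\|_{H^1}.
\end{equation}
Also $\nu$ is a bounded functional on $H^1(M)$. As $M$ is connected,
the Poincar\'e inequality gives
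\begin{equation}\label{eq: poincare}
\|f\|_{H^1}\lesssim\|\nabla f\|_{L^2}+\Big|\int f\,d\nu\Big| .
\end{equation}
By \eqref{eq: approx}, for large $K$ this also holds with $V\,dz$ in
place of $d\nu$.

The \emph{$V$-length} of a piece of trajectory is the integral of $V$
along it. The \emph{mass} of a subset of $SM$ is the integral of $V$
over it. Let $\tau(\omega,t)$ be the $V$-length of the separatrix
$\omega$ up to time $t$, and let
$$m(\omega,\delta)=\tau\big(\omega,\ell(\omega,\delta)\big).$$
This is a nonincreasing function of $\delta$.

\begin{prop}\label{prop: long}
For every large $K$ there is $\delta\in[e^{-K},e^{-bK}]$ such that
$$\big|\{\omega\in\Omega: m(\omega,\delta)<\delta^{\eps-1}\}\big|
\le2b\,\Theta .$$
\end{prop}

The proof occupies the rest of the section.

\subsection{Choosing the scales}
For $k\in J=[bK,K]$ put
$$\delta_k=e^{-k},\qquad R_k=e^{(1-\eps)k+A},$$
where $A\in[0,\sqrt K]$ is to be chosen. At scale $k$, call $\omega$
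\begin{itemize}
\item \emph{long} if $m(\omega,K\delta_k)\ge KR_k$;
\item \emph{short} if $m(\omega,\delta_k/K)\le R_k/K$;
\item \emph{undecided} otherwise.
\end{itemize}
Let $\cL_k$ and $\cI_k$ be the sets of long and of undecided
separatrices.

Fix $\omega$, and let $g(k)$ be $\log m(\omega,e^{-k})$ truncated to
take values in $[0,2K]$. This function is nondecreasing. If
$\omega\in\cI_k$ then
$$g(k-\log K)-\log K<(1-\eps)k+A<g(k+\log K)+\log K .$$
So $A$ lies in an interval whose length, integrated over $k\in J$, is
at most $6K\log K$. By Fubini's theorem we can fix $A$ so that
\begin{equation}\label{eq: undecided}
\int_J|\cI_k|\,dk\le 6\Theta\sqrt K\log K=o(K).
\end{equation}

\subsection{The test functions}
For a vector $\zeta\in SM$, let $S_k(\zeta)\le\infty$ be the least
$V$-length of a piece of its trajectory, forward or backward, joining
it to a $\delta_k$-passage. Fix a smooth nonincreasing function $\psi$
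equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Set
$$v_k=\psi(S_k/R_k),\qquad U_k=T_{\delta_k}v_k .$$
The function $v_k$ is even and equals $1$ over $\Sigma_{\delta_k}$. It
is Lipschitz along trajectories, with $|Xv_k|\lesssim V/R_k$. The
coordinates $(\omega,s,t)$ show that $\{v_k\neq0\}$ has mass
$O(\delta_kR_k)$. It follows that $U_k$ is even and admissible, that
$U_k=1$ over $\Sigma_{2\delta_k/3}$, and that $XU_k=T_{\delta_k}Xv_k$.

Write $\|f\|_\pm^2=\int_{SM}V^{\pm1}f^2$. Since $V$ is constant on
fibers, $|\ip{f}{Hf'}|\le\|f\|_-\|f'\|_+$. The operators $T_{\delta_k}$
and $\delta_kYT_{\delta_k}$ are uniformly bounded in both norms, so
\begin{equation}\label{eq: norms}
\begin{aligned}
\|U_k\|_+^2&\lesssim\delta_kR_k, &\qquad
\|YU_k\|_+^2&\lesssim R_k/\delta_k,\\
\|XU_k\|_-^2&\lesssim\delta_k/R_k, &
\|YXU_k\|_-^2&\lesssim1/(\delta_kR_k).
\end{aligned}
\end{equation}
Put $B(k,l)=\ip{XU_k}{HYU_l}$. By Lemma \ref{lem: energy}(b),
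$$\cE(U_k,U_l)=B(k,l)+B(l,k).$$
For $l\le k$, \eqref{eq: norms} gives $|B(k,l)|\lesssim e^{-(k-l)/2}$.
In particular $\cE(U_l)\lesssim1$, and hence for all $k,l\in J$
$$|\ip{XU_k}{X(U_l)_0}|\lesssim\|XU_k\|_-\sup V^{1/2}\lesssim\eta .$$
The last formula of Lemma \ref{lem: energy}(b) and an integration by
parts now give
\begin{equation}\label{eq: parts}
B(k,l)=\ip{HYXU_k}{U_l}+O(\eta).
\end{equation}
By \eqref{eq: norms} the first term on the right is at most a constant
times $(\delta_lR_l/\delta_kR_k)^{1/2}=e^{-\eps(l-k)/2}$. Using this
bound when $l\ge k$, we obtain for all $k,l\in J$
\begin{equation}\label{eq: far}
|B(k,l)|\lesssim e^{-\eps|l-k|/2}+\eta .
\end{equation}

\subsection{Nearby scales}
When $k$ and $l$ are close we need the asymptotic value of $B(k,l)$,
including its constant.

\begin{lem}\label{lem: near}
There is an integrable function $\beta$ on $\R$, independent of $K$,
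with $\int\beta=\frac12$ and the following property. For each fixed
$D$, uniformly for $k,l\in J$ with $|l-k|\le D$,
$$B(k,l)=|\cL_k|\,\beta(l-k)+O_D\big(|\cI_k|^{1/2}\big)+o(1).$$
\end{lem}

\begin{proof}
Write $j=l-k$, $\delta=\delta_k$, $R=R_k$ and
$\lambda=R_k/R_l=e^{-(1-\eps)j}$. The words long, short and undecided
refer to scale $k$, and constants may depend on $D$. Call a function
$f$ on $SM$ \emph{negligible} if
$$\|f\|_+^2\lesssim\big(|\cI_k|+o(1)\big)\,\delta R,$$
and call a set negligible if its indicator is.

\smallskip
\emph{Step 1. Only long separatrices contribute.}
If $\omega$ is long and $|s|<K\delta/2$, the trajectory
$\zeta(\omega,s,\cdot)$ makes no $K\delta/2$-passage during $V$-length
$KR/2$ after its start. So a vector has at most one representation
$\pm\zeta(\omega,s,t)$ with $\omega$ long, $|s|\lesssim\delta$, $t>0$
and $\tau=\tau(\omega,t)\lesssim R$. For a compactly supported
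Lipschitz function $\Phi$ on $\R\times[0,\infty)$, let $\Phi^\flat$ be
the function equal to $\Phi(s/\delta,\tau/R)$ at these vectors and to
$0$ elsewhere. Then $\|\Phi^\flat\|_+^2\lesssim\delta R$. Put
$$F(\sigma,\rho)=\chi'(\sigma)\psi'(\rho),\qquad
G(\sigma,\rho)=\chi(e^j\sigma)\psi(\lambda\rho).$$
We claim that
\begin{equation}\label{eq: model}
\delta R\,V^{-1}\,YXU_k-F^\flat\quad\text{and}\quad U_l-G^\flat
\quad\text{are negligible.}
\end{equation}

Using its nearest $\delta_l$-passage, write a vector with $v_l\ne0$ as
$\pm\zeta(\omega,s,t)$ with $|s|<\delta_l$. The trajectory up to time
$t$ has $V$-length $S_l\le2R_l$ and makes no further
$\delta_l$-passage. The vectors for which $\omega$ is undecided form a
negligible set.

Suppose that $\omega$ is short. Its $\delta/K$-strip ends at a
singularity with position $(s_1,t_1)$, where $|s_1|<\delta/K$ and
$\tau(\omega,t_1)\le R/K$. Slide forward the smallest transverse
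segment containing the offsets $0,s,s_1$. It meets a singularity at a
time in $(0,t_1]$. So if $|s|<\delta_l-\delta/K$, the trajectory
$\zeta(\omega,s,\cdot)$ makes another $\delta_l$-passage within
$V$-length $2R/K$. The other values of $s$ have measure $2\delta/K$.
Hence the vectors for which $\omega$ is short have mass $O(\delta
R/K)$.

Finally, if $\omega$ is long, $|s|<\delta_l$ and $\tau\le3R_l$, then
the nearest $\delta_l$-passage to $\zeta(\omega,s,t)$ is the initial
one, and $S_l=(1+o(1))\tau$. Thus $v_l=\psi(\lambda\tau/R)+o(1)$ at
this vector. Taking $l=k$ in the above, we also have
$RV^{-1}Xv_k=\psi'(\tau/R)+o(1)$ there, with the opposite sign at the
reversed vector. This describes the bounded functions $v_l$ and
$RV^{-1}Xv_k$ up to negligible errors. Now apply $T_{\delta_l}$ to
$v_l$ and $\delta YT_\delta$ to $Xv_k$. These operators are bounded in
our norms, and in the strip of a long separatrix they are convolutions
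in $s$. This proves \eqref{eq: model}.

\smallskip
\emph{Step 2. Coordinates adapted to the fibers.}
Suppose that $R/\sqrt K\le\tau(\omega,t)\lesssim R$. Then
$t\gtrsim\eta^2R/\sqrt K\ge(\eta K)^{-1/2}$, so $t\ge1$. Let
$\xi(\omega,s,t)$ be the vector $\zeta(\omega,0,t)$ turned about its
base point through the angle $-s/t$. Area on $M$ is $t\,dt\,d\omega$,
so in these coordinates too the measure on $SM$ is
$d\omega\,ds\,dt/2\pi$.

Suppose that two distinct such pairs $(\omega,t)$ and $(\omega',t')$,
with $\omega,\omega'$ long and $t\le t'$, end at the same point $z$.
Then
\begin{equation}\label{eq: angle}
\text{the lines they span at $z$ make an angle at least }
2\sqrt K\,\delta/t .
\end{equation}
Otherwise the shorter segment, traced back from $z$, would run
alongside $\omega'$, backward or forward, within distance $2\sqrt
K\delta$ and for a $V$-length $O(R)$. Its singular endpoint would then
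lie in the $K\delta$-strip of $\omega'$, which is impossible.

We may therefore define $\Phi^\sharp$ to be $\Phi(s/\delta,\tau/R)$ at
the vectors $\pm\xi(\omega,s,t)$ with $\omega$ long, $|s|\lesssim\delta$
and $R/\sqrt K\le\tau\lesssim R$, and $0$ elsewhere. We claim that
$\Phi^\flat-\Phi^\sharp$ is negligible.

The vectors with $\tau\le2R/\sqrt K$ in either system of coordinates
have mass $O(\delta R/\sqrt K)$. Consider any other vector at which
$\Phi^\flat$ or $\Phi^\sharp$ is nonzero. By plane geometry in the
$K\delta$-strip of the long separatrix, it has, up to sign, both
representations
$$\xi(\omega,s,t)
=\zeta\big(\omega-s/t,\ t\sin(s/t),\ t\cos(s/t)\big).$$
The two resulting values of $(s/\delta,\tau/R)$ differ by $o(1)$. One
of $\omega$ and $\omega-s/t$ is long. The other is not short, because
for a $V$-length at least $R/\sqrt K$ its $\delta/K$-strip stays inside
the $K\delta$-strip of the long one, apart from a small piece at their
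common origin. If both are long, $\Phi^\flat-\Phi^\sharp=o(1)$ at our
vector. The vectors for which one of them is undecided have mass
$O(|\cI_k|\delta R)$, as one sees by computing in the corresponding
coordinates. This proves the claim. With \eqref{eq: parts} and
\eqref{eq: model} it gives
\begin{equation}\label{eq: reduced}
B(k,l)=\frac1{\delta R}\ip{V\,HF^\sharp}{G^\sharp}
+O\big(|\cI_k|^{1/2}\big)+o(1).
\end{equation}

\smallskip
\emph{Step 3. The computation in a fiber.}
Let
$$h(\sigma)=\frac1\pi\,\mathrm{p.v.}\!\int_\R
\frac{\chi'(\sigma')}{\sigma-\sigma'}\,d\sigma',\qquad
c(j)=\int_\R h(\sigma)\chi(e^j\sigma)\,d\sigma .$$
Since $\chi'$ has integral zero, $|h(\sigma)|\lesssim(1+\sigma^2)^{-1}$.

In the fiber over $z$, the function $F^\sharp$ is a sum of bumps. There
are two antipodal bumps for each pair $(\omega,t)$ ending at $z$ with
$\omega$ long and $\rho=\tau/R\in[1,2]$. In terms of the angle
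$\alpha\in[-\pi,\pi]$ from its center, a bump is
$\psi'(\rho)\chi'(\sigma)$, where $\sigma=-t\alpha/\delta$. It has mean
zero, and $\frac12\cot\frac\alpha2-\frac1\alpha$ is smooth for
$|\alpha|<2\pi$. So its image under $H$ is
$$-\psi'(\rho)h(\sigma)+O(\delta^2/t^2).$$
By \eqref{eq: angle}, $G^\sharp=\chi(e^j\sigma)\psi(\lambda\rho)$ for
$|\sigma|\le\sqrt K$, and $|G^\sharp|\le1$ everywhere. Hence the bump
contributes
$$\frac{\delta}{2\pi t}\big(-\psi'(\rho)\psi(\lambda\rho)\,c(j)+o(1)\big)$$
to the fiber average of $HF^\sharp\cdot G^\sharp$. Multiply by $2V$,
integrate against $t\,dt\,d\omega$, and use $V\,dt=R\,d\rho$. Then
\eqref{eq: reduced} becomes the formula of the lemma, with
$$\beta(j)=\frac{c(j)\,d(j)}\pi,\qquad
d(j)=-\int_0^\infty\psi'(\rho)\psi(\lambda\rho)\,d\rho .$$

It remains to integrate $\beta$. We have $0\le d\le1$, and integration
by parts gives $d(j)+d(-j)=1$. With $\hat\chi(y)=\int\chi(\sigma)
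e^{-iy\sigma}d\sigma$ we have $\hat h(y)=|y|\hat\chi(y)$, so by
Plancherel's theorem
$$c(j)=\frac1\pi\int_\R f(r)f(r-j)\,dr,\qquad f(r)=e^r\hat\chi(e^r).$$
Thus $c$ is even and integrable. Since $\int_\R
f=\int_0^\infty\hat\chi=\pi\chi(0)=\pi$, we get $\int c=\pi$. Therefore
$\int\beta=\frac1{2\pi}\int c=\frac12$.
\end{proof}

\subsection{Comparison with capacity}

\begin{proof}[Proof of Proposition \ref{prop: long}]
Let $u=\int_JU_k\,dk$, so that $\cE(u)=2\iint_{J\times
J}B(k,l)\,dk\,dl$. By \eqref{eq: far}, the region $|l-k|>D$ contributes
$O(Ke^{-\eps D/2})+o(1)$. On the remaining region use Lemma
\ref{lem: near}. Its error terms integrate to $o(K)$, by
\eqref{eq: undecided} and the Cauchy--Schwarz inequality. Letting first
$K$ and then $D$ tend to infinity, we find
\begin{equation}\label{eq: upper}
\cE(u)=\int_J|\cL_k|\,dk+o(K).
\end{equation}

In particular $\cE(u)\lesssim K$. Also $\int
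u_0V\,dz\lesssim\int_J\delta_kR_k\,dk=o(1)$, so \eqref{eq: poincare}
gives $\|u_0\|_{H^1}\lesssim\sqrt K$. By the trace inequality, the
average of $u_0$ on the circle of radius $1$ about each singularity is
$O(\sqrt K)$. On the other hand $u_0=(1-b)K$ on $\Sigma_{r}$, where
$r=e^{-K}/2$. The Cauchy--Schwarz inequality along the radii of the
cones gives
\begin{equation}\label{eq: lower}
\cE(u)\ge\Theta\,\frac{\big((1-b)K-O(\sqrt K)\big)^2}{\log(1/r)}
=(1-b)^2\,\Theta K-o(K).
\end{equation}
The interval $J$ has length $(1-b)K$. So by \eqref{eq: upper} and
\eqref{eq: lower}, for large $K$ there is $k\in J$ with
$|\cL_k|\ge(1-2b)\Theta$. Every $\omega\in\cL_k$ satisfies
$m(\omega,\delta_k)\ge R_k\ge\delta_k^{\eps-1}$.
\end{proof}

\section{Illumination}\label{sec: illumination}

We obtain Theorem \ref{thm: main} from the following more precise
statement.

\begin{thm}\label{thm: strips}
Let $M$ be a flat surface and let $Z\subset M\sm\Sigma$ be a compact
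set of positive Hausdorff dimension. Then for almost every
$\omega\in\Omega$ there are arbitrarily small $\delta$ for which the
$\delta$-strip of $\omega$ meets $Z$.
\end{thm}

\begin{proof}[Deduction of Theorem \ref{thm: main}]
The trajectories with direction in $I$ cover an open subset of
$M\sm\Sigma$. If its complement had positive dimension, it would
contain a compact set $Z\subset M\sm\Sigma$ of positive dimension.
Choose $\omega\in I$ satisfying the conclusion of Theorem
\ref{thm: strips}. A point of $Z$ in the $\delta$-strip of $\omega$ is
joined to $x$ by a segment inside the strip. This segment makes an
angle at most $\arcsin(\delta/\operatorname{dist}(x,Z))$ with $\omega$.
For small $\delta$ its direction lies in $I$, a contradiction.

For the second assertion, let $O$ be a nonempty open set and let
$Z\subset O\sm\Sigma$ be a closed disc. If the $\delta$-strip of
$\omega$ meets $Z$ and $\delta$ is small, then $\omega$ meets $O$. Now
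let $O$ run through a countable base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: strips}]
Suppose not. Then there are $\delta_0>0$ and a set $\cB\subset\Omega$
of positive measure such that the $\delta$-strip of $\omega$ misses $Z$
whenever $\omega\in\cB$ and $\delta<\delta_0$. By Frostman's lemma
\cite[Theorem 8.8]{Mat}, applied to the part of $Z$ in a suitable small
disc, $Z$ supports a measure $\nu$ as in \S\ref{sec: long}, for some
$a\in(0,1]$. Take
$$b=\frac{|\cB|}{4\Theta},\qquad \eps=\frac{ab}{40}.$$
For large $K$, Proposition \ref{prop: long} gives
$\delta\in[e^{-K},e^{-bK}]$ and a set $\cB'\subset\cB$ with
$|\cB'|\ge|\cB|/2$, on which $m(\omega,\delta)\ge R$, where
$R=\delta^{\eps-1}$.

On the $\delta$-strips of the separatrices $\omega\in\cB'$ consider the
function
$$\chi(3s/\delta)\,\kappa\big(\tau(\omega,t)/R-\tfrac12\big).$$
It is supported where $|s|\le4\delta/9$ and $R/6\le\tau\le5R/6$. Since
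$\zeta$ is injective on \eqref{eq: half}, it defines a function $w$ on
$SM$, which we extend by zero. The disc of radius $\delta/2$ about any
point of the support lies in the strip. So $w$ vanishes over the
$\delta/2$-neighborhood of $\Sigma\cup Z$, and it is admissible.
Computing in the coordinates $(\omega,s,t)$,
$$\|Xw\|_-^2\lesssim\delta/R,\qquad\|Yw\|_+^2\lesssim R/\delta,\qquad
\int w_0V\,dz\gtrsim\delta R=\delta^\eps .$$
Lemma \ref{lem: energy}(a) gives $\cE(w)\lesssim1$. Since $w_0=0$ on
$Z$, we have $\int w_0\,d\nu=0$, and \eqref{eq: poincare} gives
$\|w_0\|_{H^1}\lesssim1$. Now \eqref{eq: approx} yields
$$e^{-\eps K}\le\delta^\eps\lesssim\int w_0V\,dz
\lesssim\eta^{a/4}=e^{-2\eps K},$$
which is false for large $K$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor: polygon} and
\ref{cor: mirrors}]
Glue two oppositely oriented copies of $P$ along their sides, and take
the vertices as singularities. The result is a flat surface. Its
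projection onto $P$ is Lipschitz and sends trajectories to billiard
trajectories, so Theorem \ref{thm: main} gives Corollary
\ref{cor: polygon}.

For Corollary \ref{cor: mirrors}, take a disc containing $x$ and the
mirrors in its interior, and a larger square containing the closed disc
in its interior. Cut the square open along the mirrors and double it.
This is a connected flat surface, on which almost every trajectory from
$x$ is dense. The corresponding ray therefore leaves the disc. When it
first does so it has not yet touched the square, and in the plane it
meets no further mirror.
\end{proof}

\section{Examples and questions}\label{sec: examples}

\subsection{Example}
The following variant of the torus examples in \cite[\S6]{LMW} shows
that the number of dark points can grow faster than $n$. Let
$M=\R^2/\Z^2$, let $\Sigma$ be the image of $\frac1k\Z^2$, and let
$x=0$, so that $n=k^2$. Suppose that $y$ has order $q$ in $M$, with
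$1<q<k$. A segment from $x$ to $y$ lifts to a segment from $0$ to $v/q$
for some nonzero $v\in\Z^2$, and this contains the singularity $v/k$ in
its interior. Thus $y\in\Dark(x)$. There are at least $6q^2/\pi^2$
points of order $q$, so for large $k$
$$\#\Dark(x)\gtrsim k^3=n^{3/2}.$$

\subsection{Questions}
1. Is $\Dark(x)$ finite on every flat surface? In \S\ref{sec: long} we
let the mass $\delta_kR_k$ decay with $k$ in order to obtain
\eqref{eq: far}. The strips we find are therefore shorter than the
expected length $1/\delta$ by a factor $\delta^\eps$, and this is why
we can only detect sets of positive dimension.

\smallskip
2. Is the optimal bound in Theorem \ref{thm: bound} polynomial in $n$?
Is it of order $n^{3/2}$?

\end{document}
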